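\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cp}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pl}{\mathrm{pl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rmk}{Remark}

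\title{Random regular graphs: The optimal scale of the local spectral law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number of eigenvalues of a uniformly random $d$-regular graph on $n$ vertices in short intervals. For every degree $3\le d\le n/2$ and every fixed $\beta$, we prove that with probability $1-n^{-\beta}$ the Kesten--McKay law (the semicircle law, if $d\to\infty$) holds simultaneously on all intervals of length at least $C\sqrt{\log n}/n$. We also prove that, at this level of probability, the order $\sqrt{\log n}/n$ cannot be reduced for any degree. Along the way we show, for degrees up to any power of $\log n$, that the entries of the eigenvectors have Gaussian moments up to a polynomially small error.
\end{abstract}

\section{Introduction}

Let $\cG$ be chosen uniformly among the simple $d$-regular graphs on $\{1,\ldots,n\}$, where $nd$ is even and $3\le d\le n/2$, and let $A$ be its adjacency matrix. Write $\cN_I$ for the number of eigenvalues of $A/\sqrt{(d-1)(1-d/n)}$ in an interval $I$. For large $n$, the empirical spectral distribution (ESD) of this matrix is close to the Kesten--McKay law \cite{McK81,TVW}, with density
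\[
f_d(x)=\frac{d(d-1)\sqrt{4-x^2}}{2\pi\,(d^2-(d-1)x^2)},\qquad -2<x<2 .
\]
As $d\to\infty$, $f_d$ converges uniformly to the semicircle density. This paper treats three questions.
\begin{itemize}
\item[(i)] The local law. On how short an interval is $\cN_I$ still close to $n\int_I f_d$?
\item[(ii)] Its breakdown. On which scale does this approximation cease to hold?
\item[(iii)] The eigenvectors. How close to Gaussian are their entries? For small degrees our answers to (i) and (ii) depend on this.
\end{itemize}

Dumitriu and Pal \cite[Theorem 2]{DP} proved, for $d=(\log n)^\gamma$, that the local law holds with probability $1-o(1/n)$ on intervals of length of order $d^{-\alpha}$, where $\alpha<\min(1,1/\gamma)$. Tran, Vu and Wang \cite{TVW} reached a length of about $d^{-1/10}$ whenever $d\to\infty$, and Geisinger \cite{Gei} reached $1/\log n$ for fixed $d$. Switching methods then brought the scale close to the mean spacing $1/n$. Bauerschmidt, Knowles and Yau \cite{BKY} obtained $(\log n)^4/n$ for $(\log n)^4\le d\le n^{2/3}(\log n)^{-4/3}$. The scale $(\log n)^C/n$ was obtained for large fixed $d$ by Bauerschmidt, Huang and Yau \cite{BHY}, and for all fixed $d\ge3$ by Huang and Yau \cite{HY}; see also the rigidity estimates of Huang, McKenzie and Yau \cite{HMY}. He \cite{He} obtained $n^{-1+\eps}$ for $n^\eps\le d\le n/2$.

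More recently, the eigenvalue process at a fixed bulk energy was shown to converge to that of the Gaussian Orthogonal Ensemble. This is due to Bourgade and Huang \cite{BH} for $(\log n)^{24}\ll d\le n^{1/2}$, and to He, Huang and Wang \cite{HHW} and OpenAI \cite{OAI} for fixed $d$. Such a limit theorem describes a typical window. A law that holds on every interval must also control the exceptional windows.

The classical ensembles suggest where the threshold lies. The largest bulk gap of the Gaussian Unitary Ensemble has order $\sqrt{\log n}/n$ (Ben Arous and Bourgade \cite{BB}), and $\beta$-ensembles obey a local law with the corresponding Gaussian tails (Bourgade, Mody and Pain \cite{BMP}). Independent points leave gaps of order $\log n/n$, so a proof that goes below that length has to use the repulsion between eigenvalues. Our main result reaches the threshold for all degrees and on the whole real line.

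\begin{theorem}\label{main}
Fix $\delta,\beta>0$. There are constants $C$ and $n_0$ such that the following holds for all $n\ge n_0$ and all $3\le d\le n/2$. With probability at least $1-n^{-\beta}$,
\begin{equation}\label{law}
\Bigl|\cN_I-n\int_I f_d(x)\,dx\Bigr|<\delta n|I|
\end{equation}
simultaneously for all intervals $I\subset\rr$ of length $|I|\ge C\sqrt{\log n}/n$.
\end{theorem}

The second result shows that the scale is optimal.

\begin{theorem}\label{sharp}
There are absolute constants $\delta,C>0$ with the following property. Fix $t>0$. For all large $n$ and all $3\le d\le n/2$, with probability at least $n^{-Ct^2}$, \eqref{law} fails for some interval of length $|I|\ge t\sqrt{\log n}/n$.
\end{theorem}

\begin{rmk}\label{normal}
The densities $f_d$ are equicontinuous. Hence, after halving $\delta$, one may drop the factor $1-d/n$ when $d=o(n)$, and replace $f_d$ by the semicircle density when $d\to\infty$. Thus Theorem \ref{main} contains \cite[Theorem 2]{DP}. By Theorem \ref{sharp}, that statement, with its probability $1-o(1/n)$, is false on every scale $o(\sqrt{\log n}/n)$. We do not determine the best constants, and we do not claim that failure is likely for small $t$.
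\end{rmk}

For bounded degrees, a few cycles lying close together can carry a localized eigenvector. We exclude this as follows, in terminology close to that of \cite{Bor}.

\begin{defn}
Let $R=\lceil(\log\log n)^2\rceil$. A cycle is \emph{short} if its length is at most $R$. A \emph{tangle} is a connected subgraph with at most $R$ vertices, minimum degree at least two, and more edges than vertices. A graph is \emph{tame} if it has no tangle and at most $n^{1/4}$ vertex-disjoint short cycles. A property holds for \emph{nearly all tame graphs} if the probability that $\cG$ is tame and lacks it is $O(n^{-\beta})$ for every $\beta$.
\end{defn}

\begin{theorem}\label{vectors}
Fix $\gamma,\gamma'>0$, and let $3\le d\le(\log n)^\gamma$. Let $\lambda_1\ge\cdots\ge\lambda_n$ be the eigenvalues of $A/\sqrt{d-1}$, with real orthonormal eigenvectors $u_1=n^{-1/2}\one,u_2,\ldots,u_n$. Then $\cG$ is tame with probability $1-n^{-1+o(1)}$ or more, and nearly all tame graphs have the following properties.
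\begin{itemize}
\item[(i)] For $k\ge2$, $|\lambda_k|\le2+n^{-1/100}$ and $\|u_k\|_\infty\le(\log n)^{C(\gamma)}/\sqrt n$.
\item[(ii)] Let $J\subset\{2,\ldots,n\}$ index eigenvalues in an interval of length $(\log n)^{\gamma'}/n$, and let $(x,y)$ be a uniformly chosen directed edge of the given graph. Every mixed moment of order at most $(\log n)^{3/4}$ of $(\sqrt n\,u_k(x),\sqrt n\,u_k(y))_{k\in J}$ is within $n^{-1/6000}$ of the same moment of the centered Gaussian vector with the same covariance.
\end{itemize}
\end{theorem}

The proofs of Theorems \ref{main} and \ref{sharp} rest on two facts. First, a random switching is reversible, so the change it causes in the logarithm of the characteristic polynomial has mean zero against every symmetric weight. If the local law fails, this change has a drift. Second, the drift survives a weight as strong as $e^{cp^2}$, where $p$ is the number of eigenvalues expected in the window. Together they give the failure probability $e^{-cp^2}$. For small degrees a single switching can change this weight by a large factor, and Theorem \ref{vectors}(ii) is what keeps that factor under control.

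Several tools come from earlier work. Resampling the boundary of a ball is from \cite{BHY,HY}, the induction over scales is from \cite{BKY}, and concentration through exchangeable pairs is due to Chatterjee \cite{Cha}. For fixed $d$, Theorem \ref{vectors}(i) is essentially contained in \cite{HY}. Theorem \ref{vectors}(ii) uses the entropy method of Backhausz and Szegedy \cite{BS}. He, Huang and Wang \cite{HHW} made that method quantitative by adding noise whose covariance is the imaginary part of the resolvent, and obtained fourth moments in the bulk for fixed $d$. They also combine Gaussian eigenvectors with the exact formula for a switching. We use the same noise, but we need moments of growing order, growing degrees and the spectral edges.

Section \ref{coarse} proves a local law on polylogarithmic scales for small degrees, and Theorem \ref{vectors}(i). Section \ref{fine} proves Theorems \ref{main} and \ref{sharp}. Section \ref{gauss}, which does not use Section \ref{fine}, proves Theorem \ref{vectors}(ii). The Appendix contains the computations on the regular tree.

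\section{The Kesten--McKay law on polylogarithmic scales}\label{coarse}

In this section $3\le d\le(\log n)^\gamma$, $h=(d-1)^{-1/2}$ and $H=hA$. The letters $c,C$ denote positive constants independent of $n$ and $d$, and $\pl$ denotes a fixed power of $\log n$. All three may change from line to line. We always assume that $n$ is large.

\subsection{Basic definitions}\label{defs}

For $z=E+i\eta$ with $\eta>0$, put
\[
K=n\eta,\qquad G=(H-z)^{-1},\qquad c_k=\frac1{n(\lambda_k-z)},\qquad s=\sum_{k\ge2}c_k .
\]
A dot denotes the derivative $\eta\,\partial_z$. We use Ward's identity and its standard consequences:
\begin{equation}\label{ward}
\sum_v|G_{ov}|^2=\frac{\im G_{oo}}{\eta},\qquad |\dot G_{ov}|\le\max_x\im G_{xx},\qquad |\dot s|\le\im s .
\end{equation}
In particular, $\eta\max_{o,v}|G_{ov}|$ is nondecreasing in $\eta$.

Let $m$ be the root of $m^2+zm+1=0$ with $|m|<1$, and put
\[
\zeta=-hm,\qquad m_d=\frac m{1-\zeta^2}.
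\]
Then $m_d$ is the Stieltjes transform of $f_d$, and the resolvent of the infinite $d$-regular tree has entries $m_d\zeta^{\dist(o,v)}$. We have $|\zeta|\le h\le2^{-1/2}$ and $|m_d|\le2$, and $m_d$ is H\"older continuous of order $1/2$, uniformly in $d$.

Let $\omega=(w,x,y,x',y')$, where $(x,y)$ and $(x',y')$ are independent uniform directed edges of $\cG$, and $w$ is a uniform neighbor of $x$ other than $y$. We write $\av{\cdot}$ for the average over $\omega$ with the graph fixed. Call $\omega$ \emph{valid} if $x,y,x',y'$ are distinct and $xy'$, $x'y$ are not edges. The \emph{switching} then replaces $xy,x'y'$ by $xy',x'y$, and $\omega$ by $(w,x,y',x',y)$. Switched objects carry a tilde. The switching is a measure-preserving involution of the valid pairs $(\cG,\omega)$. Therefore
\begin{equation}\label{odd}
\EE\av{F}=0
\end{equation}
whenever $F(\cG,\omega)$ vanishes on invalid pairs and changes sign under the switching. Let $\chi$ be the indicator that $\omega$ is valid and both $\cG$ and $\tilde\cG$ are tame.

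With $\mathbf a=e_x-e_{x'}$ and $\mathbf b=e_y-e_{y'}$, we have $\tilde H=H-h(\mathbf a\mathbf b^T+\mathbf b\mathbf a^T)$. Let $M=(\mathbf a\ \mathbf b)^TG\,(\mathbf a\ \mathbf b)$, a symmetric $2\times2$ matrix. Then
\begin{equation}\label{det}
\frac{\det(\tilde H-z)}{\det(H-z)}=D(M):=1-2hM_{12}-h^2\det M,\qquad
\tilde s-s=-\frac{\dot D}{KD},\qquad|\tilde s-s|\le\frac\pi K .
\end{equation}
The last bound holds because the two eigenvalue counting functions differ by at most one. Put $Y=\log D$ if the principal logarithm has modulus at most one, and $Y=0$ otherwise. Then $Y$ changes sign under the switching.

By the spectral theorem,
\begin{equation}\label{meanM}
\bar M:=\av M=2\begin{pmatrix}s&s_1\\ s_1&s\end{pmatrix},\qquad s_1=\frac{1-1/n+zs}{dh}.
\end{equation}
When $\bar M$ is bounded, this gives $D(\bar M)=1-4h^2q(s)+O(1/n)$, where
\[
q(s)=s^2+\frac{d-1}d(1+zs)-\frac{d-1}{d^2}(1+zs)^2 .
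\]
Since $1+zm_d=dh\zeta m_d$, we have $q(m_d)=0$. Computing the discriminant, we get
\begin{equation}\label{quad}
q(m_d+\varrho)=B\varrho+B'\varrho^2,\qquad B^2=\Bigl(1-\frac1d\Bigr)^2(z^2-4),\qquad B'=1-\frac{d-1}{d^2}z^2 .
\end{equation}

\subsection{Cycles and tangles}

An edge is \emph{free} if no short cycle comes within distance $R$ of it. Call $\omega$ \emph{clean} if its two edges are free and at distance more than $R$. If the graph has at most $n^{1/4}$ disjoint short cycles, then only $n^{1/4+o(1)}$ edges are not free, because $d^R=n^{o(1)}$. Hence all but a fraction $n^{-1/2}$ of the $\omega$ are clean.

\begin{lemma}\label{tame}
\textup{(i)} Switching any edge with a free edge at distance more than $R$ creates no new short cycle or tangle. In particular, $\chi=1$ if $\cG$ is tame and $\omega$ is clean.

\textup{(ii)} Fix $k\ge1$. With probability at least $1-n^{-k+o(1)}$, fewer than $k$ switchings suffice to make $\cG$ tame.
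\end{lemma}

\begin{proof}
(i) Let $x'y'$ be the free edge. A new short cycle or tangle $F$ contains a new edge, say $xy'$. Delete the new edges from $F$ and consider the component of $y'$. It is a tree and does not contain $x'$, since $x'y'$ is free. It contains neither $x$ nor $y$, since these are far away. So this tree is attached to the rest of $F$ by one edge, and $F$ has a vertex of degree one. This is a contradiction.

(ii) A given graph $F$ with $e(F)\le\sqrt n$ edges is contained in $\cG$ with probability at most $(2d/n)^{e(F)}$. Indeed, an edge of $F$ can be removed by at least $nd/2$ switchings that keep the other edges of $F$, and it can be restored by at most $d^2$. Thus $l=\lceil n^{1/4}\rceil$ disjoint short cycles occur with probability at most $(R(2d)^R)^l/l!\le e^{-l}$.

Suppose that they do not occur. As long as there is a tangle, switch one of its edges with a distant free edge. If this happens $k$ times, then by (i) the original graph has $k$ tangles, each with an edge that lies in none of the later ones. Add them in reverse order. Each one increases the number of edges minus the number of vertices by at least one, since it is connected and has minimum degree at least two. So $\cG$ has a subgraph with $v\le kR$ vertices and $v+k$ edges. The probability of this is at most $\sum_{v\le kR}n^vv^{2(v+k)}(2d/n)^{v+k}=n^{-k+o(1)}$.
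\end{proof}

\subsection{From the tree to the graph}

Fix a large constant $a$, and then a much larger constant $b$. Put
\[
\eps=(\log n)^{-a},\qquad j=\lceil(\log n)^{a+3}\rceil,\qquad K_1=(\log n)^b,\qquad
\mathbf D=\{|E|\le d,\ K_1/n\le\eta\le d\}.
\]
Let $\ell$ be the least integer with $h^\ell\le j^{-4}$. Then $\ell=O(\log\log n)$, and $d^\ell$ is at most a power of $\log n$ that does not depend on $b$.

For a directed edge $e=(x,y)$, put $\phi_e=\phi_{xy}=e_y-\zeta e_x$. From $-mz=1+m^2$ and $m^2=(d-1)\zeta^2$ we get
\begin{equation}\label{rec}
(1-\zeta^2)e_x=m(H-z)e_x+\zeta\sum_{y\sim x}\phi_{xy},\qquad
\phi_{xy}=m(H-z)e_y+\zeta\sum_{v\sim y,\ v\ne x}\phi_{yv}.
\end{equation}
Let $A^{(k)}_{ov}$ count the nonbacktracking paths of length $k$ from $o$ to $v$. Iterating \eqref{rec} gives
\begin{equation}\label{paths}
G_{ov}-m_d\sum_{k\le\ell}\zeta^kA^{(k)}_{ov}=\frac{\zeta^{\ell+1}}{1-\zeta^2}\sum\phi_e^TGe_v .
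\end{equation}
The last sum runs over the nonbacktracking paths of length $\ell+1$ from $o$, and $e$ is the last edge of the path. Let $\Lambda(z)$ be the largest modulus of \eqref{paths} over $o$ and $v$.

In a tame graph, a ball of radius $\ell+1$ contains at most one cycle, so $A^{(k)}_{ov}\le2$ for $k\le\ell+1$. The term subtracted from $G_{ov}$ is therefore bounded by $14$ on the upper half-plane, and $\Lambda\le2\eps$ implies $\max|G_{ov}|\le15$.

Let $N$ be the $5\times5$ matrix of the entries of $G$ indexed by $\omega$. Let $P$ be its value when $w,x,y$ and $x',y'$ lie in two disjoint infinite trees. Put $V(z)=\av{\|N-P\|^2}$.

\begin{prop}\label{weak}
Nearly all tame graphs satisfy $\Lambda\le\eps$ and $V\le K^{-1/5}$ throughout $\mathbf D$.
\end{prop}

The proof alternates between the next two lemmas.

\begin{lemma}\label{mean}
Outside an event of probability $e^{-j}$, the following holds for all $z\in\mathbf D$. If $\cG$ is tame and $\Lambda\le2\eps$ on the segment from $z$ to $E+id$, then $V(z)\le K^{-1/5}$.
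\end{lemma}

\begin{proof}
By the resolvent identity, the switching replaces $N$ by $\Theta(N)$, where $\Theta$ is a rational involution with denominator $D$. Switching two infinite trees gives two infinite trees, so $\Theta(P)=P$. Also $D=1$ at $P$, since $q(m_d)=0$. Hence $\Theta$ is analytic, with bounded derivatives, in a ball of fixed radius about $P$.

Let $\varphi$ be a real function, supported in a much smaller fixed ball about $P$, with Lipschitz constant $O(1)$. Then $\varphi\circ\Theta$ is also bounded and Lipschitz. Put $F=\one_{\rm valid}(\varphi(N)-\varphi(\Theta N))$ and $W=\av F$. A switching changes $G$ by a matrix of rank at most two and norm at most $2/\eta$. Each vertex of $\omega$ is uniform, so by Cauchy--Schwarz this changes $N$ by $O(1/K)$ on average. The set of valid $\omega$ changes by a fraction $O(d/n)$. Thus $|\tilde W-W|\le Cd^2/K$. As in \cite{Cha}, \eqref{odd} now gives, for real $t$,
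\[
|\EE We^{tW}|=\tfrac12\bigl|\EE\av{F(e^{tW}-e^{t\tilde W})}\bigr|\le C|t|d^2K^{-1}\EE e^{tW}.
\]
Integrating, we get $\PP(|W|>K^{-1/4})\le2\exp(-c\sqrt K/d^2)$.

Define $\alpha_e=\phi_e^TG\phi_e-m$ and $\alpha_{ee'}=\phi_e^TG\phi_{e'}$. Take $e=(x,y)$, $e'=(x,w)$ and $f=(x',y')$. Then $\alpha_e,\alpha_{e'},\alpha_f,\alpha_{ee'},\alpha_{fe'}$ are linear in $N-P$. We apply the last bound to the real and imaginary parts of $|\alpha_{ee'}|^2$, $\alpha_e\bar\alpha_{e'}$ and $\log D$, each multiplied by a smooth cutoff equal to one near $P$. By a union bound over a net of polynomial size, outside an event of probability $e^{-j}$ we have $|W|\le2K^{-1/4}$ for these functions and all $z\in\mathbf D$. The rest of the proof is deterministic.

Let $\Delta=\tilde H-H$. In the original labels, let $\tilde N$ and $\tilde P$ be the matrices $N$ and $P$ after the switching. The resolvent identity gives
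\[
\tilde N-\tilde P=(I-\tilde P\Delta)(N-P)(I-\Delta\tilde N).
\]
On the five vertices, $\phi_{xy'}^T\tilde P=me_{y'}^T$ and $\phi_{xw}^T\tilde P=me_w^T$. Hence $\phi_{xy'}^T(I-\tilde P\Delta)=\phi_f^T$ and $\phi_{xw}^T(I-\tilde P\Delta)=\phi_{xw}^T$. So, up to $O(\|N-P\|^2)$, composition with $\Theta$ turns $\alpha_e,\alpha_{e'},\alpha_{ee'}$ into $\alpha_f,\alpha_{e'},\alpha_{fe'}$.

Our hypothesis gives $\|N-P\|\le C\eps$ for clean $\omega$, and $\|N\|\le C$ for all $\omega$. The edges $f$ and $e'$ are independent, and $\av{|\alpha_{fe'}|^2}\le C/K$ by \eqref{ward}. With $\cE=\eps V+K^{-1/4}$, it follows that
\begin{equation}\label{sib}
\av{|\alpha_{ee'}|^2}\le C\cE,\qquad\bigl|\av{\alpha_e\bar\alpha_{e'}}-|\av{\alpha_e}|^2\bigr|\le C\cE .
\end{equation}
The second identity in \eqref{rec} gives $\alpha_e=\zeta^2\sum_g\alpha_g+\zeta^2\sum_{g\ne g'}\alpha_{gg'}$, where $g,g'$ run over the $d-1$ edges that continue $e$. By \eqref{sib}, the standard deviation $\sigma_\alpha$ of $\alpha_e$ satisfies $\sigma_\alpha\le h\sigma_\alpha+Cd\sqrt\cE$. So $\sigma_\alpha\le Cd\sqrt\cE$.

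By the first identity in \eqref{rec}, the entries of $G$ on $w,x,y$ are fixed affine functions of the $\alpha$'s of the edges leaving $x$. The entries between the two blocks of $N$ are controlled by \eqref{ward}. Therefore
\[
\av{\|N-\av N\|^2}\le d^C\cE .
\]
Within the blocks, the entries of $\av N$ are normalized traces of $G$, $AG$ and $(A^2-d)G$. They are affine functions of $n^{-1}\tr G$ which take the tree values at $m_d$. Put $\varrho=s-m_d$, so that $|\varrho|\le C\eps$. Since $d^C\eps=o(1)$ for large $a$, we obtain
\begin{equation}\label{Vrho}
V\le d^C(|\varrho|^2+K^{-1/4}).
\end{equation}

Since $\log D$ changes sign under $\Theta$, the third test function has average $O(K^{-1/4})$. Expanding it about $\av N$ gives $|\log D(\bar M)|\le d^C\cE$. By \eqref{quad} and \eqref{Vrho},
\[
|\varrho|\,|B+B'\varrho|\le d^C(\eps|\varrho|^2+K^{-1/4}).
\]
Let $\sigma=d^{C'}K^{-1/8}$ with $C'$ large. If $|\varrho|\ge\sigma$, then $|B+B'\varrho|\le|\varrho|/20$. This forces $B=o(1)$, hence $1/10\le|B'|\le2$, and hence $|B|/3\le|\varrho|\le20|B|$. Now move down the segment from $E+id$. Along it $|B|$ decreases and $\sigma$ increases. As long as $|B|>3\sigma$, continuity keeps $|\varrho|<\sigma$. After that, $|\varrho|\le60\sigma$. Thus \eqref{Vrho} gives $V\le d^CK^{-1/4}\le K^{-1/5}$.
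\end{proof}

\begin{lemma}\label{entries}
Fix $z\in\mathbf D$. Let $\Omega$ be the set of tame graphs with $\Lambda(z)\le2\eps$ and $V(z)\le K^{-1/5}$. Then
\[
\PP(\cG\in\Omega,\ \Lambda(z)>\eps/2)\le n^4\bigl(\PP(\cG\text{ tame},\ \cG\notin\Omega)+e^{-j}\bigr).
\]
\end{lemma}

\begin{proof}
Put $\eps_1=K_1^{-1/20}$. Fix vertices $o,v$ and a radius $r\le\ell$. Let $(x_i,y_i)$, $i\le L\le d^{\ell+1}$, be the edges leaving the ball of radius $r$ about $o$. We bound the probability that $\cG\in\Omega$ and the following fails:
\begin{equation}\label{outgoing}
|\phi_{x_iy_i}^TGe_v|\le CL\eps_1\quad\text{for all but }3j^2\text{ indices }i.
\end{equation}

Choose free directed edges $(x_i',y_i')$ at distance more than $4R$ from $o$ and from each other. There are at least $(nd)^L/2$ choices. Switch $(x_i,y_i)$ with $(x_i',y_i')$ for every $i$. By Lemma \ref{tame}(i), the resulting graph $\hat\cG$ is tame. It has the same ball, with outgoing edges $(x_i,y_i')$, and it contains the edges $f_i=(x_i',y_i)$. From $\hat\cG$ and the assignment of the $f_i$ to its outgoing edges, one recovers $\cG$ and the choices made.

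Let $\hat G$ be the resolvent of $\hat\cG$. Say that two vertices are \emph{linked} if they are equal or their entry in $\hat G$ exceeds $\eps_1$ in modulus. Call $i$ \emph{regular} if the $2\times2$ block of $\hat G$ on $f_i$ is within $\eps_1$ of its tree value, and no endpoint of $f_i$ is linked to $v$, to any $x_k$ or $y_k'$, or to an endpoint of another $f_k$.

Let $i$ be regular. Then $\phi_{f_i}^T\hat G=me_{y_i}^T+O(\eps_1)$ at $v$ and at all vertices involved in the switchings. Row $y_i$ of $H-\hat H$ is $h(e_{x_i}-e_{x_i'})^T$. Multiplying $G=\hat G-\hat G(H-\hat H)G$ by $\phi_{f_i}^T$ and $e_v$, we get
\[
G_{y_iv}-\zeta G_{x_i'v}=\zeta(G_{x_iv}-G_{x_i'v})+O(L\eps_1).
\]
This is the inequality in \eqref{outgoing}. So if \eqref{outgoing} fails, every choice produces more than $3j^2$ irregular indices.

Now fix $\hat\cG\in\Omega$, and let $f_1,\ldots,f_L$ be independent uniform directed edges of $\hat\cG$. By \eqref{ward}, a given vertex is linked to an endpoint of $f_i$ with probability $O(\eps_1^2)$. By the bound on $V$, the block condition fails with probability $O(\eps_1^2)$. Call $i$ \emph{early} if its irregularity is already witnessed by $f_1,\ldots,f_i$. Given the preceding edges, this has probability $O(L\eps_1^2)$. Thus, outside probability $(n+1)(CL^2\eps_1^2)^j\le ne^{-j}$, fewer than $j$ indices are early, and every vertex is linked to endpoints of fewer than $j$ of the $f_i$. An irregular index that is not early is linked to an early one. So there are then at most $j+2j^2$ irregular indices.

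Counting pairs of a graph and a choice, we see that $\cG\in\Omega$ violates \eqref{outgoing} with probability at most $2\PP(\cG\text{ tame},\ \cG\notin\Omega)+2ne^{-j}$. Take a union bound over $o,v,r$.

Finally, assume \eqref{outgoing} for all $o,v,r$, and consider \eqref{paths}. If the last edge of a path does not increase the distance from $o$, then the path continues along a geodesic to a nonbacktracking path that returns to $o$. That edge therefore lies on the unique cycle of the ball or on the path joining the cycle to $o$. There are $O(\ell)$ such edges. Every other last edge leaves a ball of radius $r\le\ell$, and each edge ends at most two paths. Hence $\Lambda\le C\ell j^2h^\ell+Cd^{2\ell+2}\eps_1\le\eps/2$, if $b$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weak}]
Let $\eta_k=(1-c\eps)^kd$. Let $\pi_k$ be the probability that $\cG$ is tame and $\Lambda>\eps$ somewhere in $\mathbf D\cap\{\eta\ge\eta_k\}$. At $\eta=d$ we have $|\zeta|\le h/d$, so \eqref{paths} gives $\pi_0=0$. If $\Lambda\le\eps$ for $\eta\ge\eta_k$, then $\Lambda\le2\eps$ for $\eta\ge\eta_{k+1}$. This follows from \eqref{ward} for $G_{ov}$, and from Cauchy's estimate for the subtracted term. Lemmas \ref{mean} and \ref{entries}, with a net in $z$, give $\pi_{k+1}\le n^C(\pi_k+e^{-j})$. There are $O((\log n)^{a+1})$ steps, so the final probability is at most $\exp(C(\log n)^{a+2}-j)$. One more application of Lemma \ref{mean} gives the bound on $V$.
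\end{proof}

\subsection{The extreme eigenvalues}

\begin{proof}[Proof of Theorem \ref{vectors}\textup{(i)}]
The probability of being tame is given by Lemma \ref{tame}(ii) with $k=1$. Consider the tame graphs that satisfy Proposition \ref{weak}. For these, $\im G_{vv}\le15$ on $\mathbf D$. Hence $u_k(v)^2\le15K_1/n$, and an interval of length $\pl/n$ contains at most $\pl$ eigenvalues.

Take $\eta=n^{-3/4}$ and $2+n^{-1/100}\le|E|\le d$, and put $W=\im s$. The bound on the eigenvectors gives $\|\im M\|+\|\dot M\|\le\pl\,W$ for every $\omega$. By \eqref{det}, $\tilde W=W(1+O(\pl/K))$ whenever $Y\ne0$.

Let $M_0$ be the tree value of $M$ at the real point $E$. It is real, and $\av{\|M-M_0\|}\le Cn^{-1/40}$. Since $D$ is a real quadratic polynomial, $\im D=D'(\re M)[\im M]$, where $D'$ is the differential. Also $\im Y=(1+O(|D-1|))\im D$. Hence
\[
\im Y=D'(M_0)[\im M]+O(\pl\,W\|M-M_0\|).
\]
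By \eqref{meanM} and \eqref{quad}, the first term has average $-4h^2BW+O(\eta)$. Here $B$ is evaluated at $E$, so it is real and $|B|\ge n^{-1/200}$. For each fixed integer $k$ we therefore have
\[
\av{\chi\,(W\tilde W)^k\im Y}=W^{2k}\bigl(-4h^2BW(1+o(1))+O(\eta)\bigr).
\]
The left side has expectation zero by \eqref{odd}, and it is always at most $n^{2k}$ in modulus. With expectations restricted to the graphs under consideration, it follows that $\EE W^{2k+1}\le n^{-0.7}\EE W^{2k}+O(n^{-\beta})$ for every $\beta$. By H\"older's inequality, $\EE W^{2k+1}=O(n^{-0.7(2k+1)})$. A nontrivial eigenvalue within $\eta$ of $E$ would give $W\ge n^{-1/4}/2$. Markov's inequality with large $k$, and a union bound over a grid of energies, complete the proof.
\end{proof}

\section{Estimating the ESD on the optimal scale}\label{fine}

The argument has three steps.
\begin{itemize}
\item[] \emph{Step 1.} Compute the average of $Y$ against an exponential weight, for small degrees (Section \ref{small}) and for large degrees (Section \ref{large}).
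\item[] \emph{Step 2.} Deduce from \eqref{odd} that $s$ is close to $m_d$, and count eigenvalues (Section \ref{stieltjes}).
\item[] \emph{Step 3.} Use \eqref{odd} again to bound the probability of a deviation from below (Section \ref{lower}).
\end{itemize}

Throughout, $p=T\sqrt{\log n}$ for a fixed $T>0$, and $|E|\le E_0$. The constants $c,C$ may depend on $E_0$ but not on $T$.

We call the degree \emph{small} if $d\le(\log n)^{100}$. In this case we keep the notation of Section \ref{coarse}, as Remark \ref{normal} allows, with $\gamma=100$, $a\ge100$ and $E_0=3$. A graph is \emph{good} if it is tame and satisfies Proposition \ref{weak} and Theorem \ref{vectors}, with $\gamma'=a+b+1$.

Otherwise the degree is \emph{large}. We then put $\varkappa=1-d/n$, $h=((d-1)\varkappa)^{-1/2}$ and $K_1=d^{1/20}$, and $E_0$ is any constant. Now $\lambda_k$ are the eigenvalues of $H=hA$, and we omit the term $k=1$ from the spectral decomposition of $G$. Every graph counts as tame. Formulas \eqref{ward}--\eqref{meanM} remain true. We replace $f_d$, $m_d$ and $q$ by their limits: the semicircle density, $m$, and $s^2+zs+1$. A graph is \emph{good} if $\max_{k\ge2}|\lambda_k|\le\log n$ and
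\begin{equation}\label{input}
\max_{o,v}|G_{ov}-m\one_{o=v}|\le(\log n)^{-1/10}\qquad\text{for }|E|\le E_0,\quad K_1^{0.9}/n\le\eta\le1 .
\end{equation}
For large degrees we rely on three published results. Each holds with probability $1-O(n^{-\beta})$, for any fixed $\beta$.
\begin{itemize}
\item[-] $\max_{k\ge2}|\lambda_k|\le C_\beta$ (Cook, Goldstein and Johnson \cite{CGJ}; Tikhomirov and Youssef \cite{TY}).
\item[-] For $d\le\sqrt n$ and $K\ge C(\log n)^4$, the left side of \eqref{input} is $O((K^{-1/4}+d^{-1/4})\log n)$. This is \cite[Theorem 1.1]{BKY} with $\xi=(\log n)^2$.
\item[-] For $d\ge\sqrt n$, bounded $z$, and $K\ge n^{\eps'}$, it is at most $n^{\eps''}(K^{-1/4}+d^{-1/4})$, for any fixed $\eps',\eps''>0$ \cite[Theorem 4.2]{He}.
\end{itemize}
The last two papers normalize $A$ differently, by a factor $1+O(n^{-1/2})$, and \cite{BKY} moves $\lambda_1$ to zero. Neither affects \eqref{input}. So, for all degrees, nearly all tame graphs are good.

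Step 1 is the following proposition.

\begin{prop}\label{drift}
There are constants $\delta_0,\vartheta_0>0$ with the following property. Fix $0<\vartheta\le\vartheta_0$. Let $\cG$ be good, $p\le K\le K_1$ and $|s-m_d|\le2\delta_0$. Let $\Xi$ be a real function of the valid $\omega$ with $|\Xi|\le\vartheta p^2|\tilde s-s|$. Then
\[
\av{\chi Ye^\Xi}=\mathcal Z\,\bigl[\log(1-4h^2q(s))+O(\sqrt\vartheta\,h^2)\bigr]
\]
for some number $\mathcal Z\in[e^{-p},e^p]$. The implied constant does not depend on $\vartheta$.
\end{prop}

\subsection{Small degrees}\label{small}

Put $\xi_k=\sqrt n\,(\mathbf a^Tu_k,\mathbf b^Tu_k)^T$ and $W_k=\xi_k\xi_k^T-\av{\xi_k\xi_k^T}$, so that $M-\bar M=\sum_{k\ge2}c_kW_k$. Let $z_1=E+iK_1/n$, $\eta_2=K_1/(\eps n)$ and $J=\{k\ge2:|\lambda_k-E|\le\eta_2\}$. For clean $\omega$, we claim that
\begin{equation}\label{near}
M-\bar M=\sum_{k\in J}(c_k(z)-c_k(z_1))W_k+O(\eps),\qquad
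\dot M-\av{\dot M}=\sum_{k\in J}\dot c_kW_k+O(\eps).
\end{equation}
Indeed, $M(z_1)$ is within $C\eps$ of its tree value by Proposition \ref{weak}. The indices outside $J$ contribute $O(\eps)$ to $M(z)-M(z_1)$ and to $\dot M$, because
\[
\frac{K_1}n\sum_{|\lambda_k-E|>\eta_2}\frac{u_k(v)^2}{(\lambda_k-E)^2}\le2\eps\im G_{vv}(E+i\eta_2)\le30\eps .
\]
For all $\omega$, both $M$ and $\dot M$ are at most $\pl$ by \eqref{ward}. So the $\omega$ that are not clean contribute at most $n^{-1/2+o(1)}$ to any moment of order $O(p)$.

The coefficients in \eqref{near} are bounded by $|c_k|\le1/p$, and $\sum_{k\ge2}|c_k|^2=\im s/K\le C/p$. Since $|J|\le\pl$ and $\pl^{\,p}=n^{o(1)}$, Theorem \ref{vectors}(ii) applies to moments of order $O(p)$ of these sums. Up to an error $n^{-c}$, we may compute them as if the $\xi_k$ were Gaussian. The $\xi_k$ are then independent, since they are uncorrelated, and each has covariance $2\bigl(\begin{smallmatrix}1&\rho_k\\ \rho_k&1\end{smallmatrix}\bigr)$ with $\rho_k=\lambda_k/(dh)$. The resulting centered Gaussian quadratic forms have $L^l$ norm at most $C(\sqrt{l/p}+l/p)$. Therefore
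\[
S:=\sqrt p\,\bigl(\|M-\bar M\|+\|\dot M-\av{\dot M}\|\bigr)
\]
satisfies $\av{S^l}\le(Cl)^{l/2}$ for $1\le l\le p$. Let $\cM$ be the set of clean $\omega$ with $S\le\delta_0\sqrt p$. By Markov's inequality,
\begin{equation}\label{subg}
\av{\one_{\cM^c}}\le e^{-cp},\qquad\av{\one_\cM e^{cS^2}}\le2 .
\end{equation}
Note that $e^{-cp}$ is smaller than any fixed power of $h/\log n$.

\begin{proof}[Proof of Proposition \ref{drift} for small degrees]
Take $\delta_0$ so small that $D(M)$ and $D(\bar M)$ are within $1/4$ of one on $\cM$. On this set $\chi=1$, and \eqref{det} gives
\begin{equation}\label{Yexp}
Y=\log D(\bar M)-2h(M_{12}-\bar M_{12})+O(h^2S/\sqrt p).
\end{equation}
By \eqref{meanM}, $\av{\dot M}=O(1)$ and $\av{\dot M_{12}}=O(h)$. So $|\dot D|\le C(h^2+hS/\sqrt p)$ on $\cM$. With $\nu=h\sqrt{\vartheta p}$, this gives $|\Xi|\le C\nu(\nu+S)$ on $\cM$.

Let $\mathcal Z=\av{\one_\cM e^\Xi}$, and let $\av\cdot_*$ be the average with weight $\one_\cM e^\Xi/\mathcal Z$. We always have $|\Xi|\le\pi\vartheta p$ and $|Y|\le1$. So, if $\vartheta_0$ is small, $\mathcal Z$ lies in the stated range, and $\cM^c$ contributes $O(\mathcal Ze^{-cp})$ to $\av{\chi Ye^\Xi}$.

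By \eqref{subg}, $\mathcal Z\ge ce^{-C\nu^2}$ and $\av{e^{cS^2/2}}_*\le Ce^{C\nu^2}$. Jensen's inequality then gives $\av S_*\le C(1+\nu)$. We claim also that
\[
|\av{M_{12}-\bar M_{12}}_*|\le C\nu/\sqrt p=C\sqrt\vartheta\,h .
\]
For $\nu\ge1$ this follows from the bound on $\av S_*$. For $\nu\le1$ it follows from $\av{M_{12}-\bar M_{12}}=0$, the bound $|e^\Xi-1|\le C\nu e^{CS}$ on $\cM$, and \eqref{subg}. Averaging \eqref{Yexp} completes the proof.
\end{proof}

\subsection{Large degrees}\label{large}

\begin{lemma}\label{dense}
Let the degree be large, $\cG$ good, $p/2\le K\le K_1$ and $s=O(1)$. Then $Y=\log D$ and $|Y|+|\dot Y|\le ChK_1$ for all $\omega$. Moreover,
\begin{gather*}
\av{\chi Y}=-4\varkappa^2h^2q(s)+o(h^2),\qquad\av{\chi(|Y|^2+|\dot Y|^2)}\le Ch^2/p,\\
\av{\chi(\im\dot Y)^2}=16\varkappa^2h^2\sum_{k\ge2}(\im\dot c_k)^2+o(h^2/p).
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{input} and \eqref{ward}, the entries of $G$ and $\dot G$ are at most $K_1$ for $1/n\le\eta\le1$. This gives the first assertion. It also gives
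\[
\sum_{k\ge2}\frac{u_k(v)^2}{|\lambda_k-z|}\le C+C\int_\eta^1\im G_{vv}(E+it)\frac{dt}t\le\Gamma:=CK_1\log n .
\]
Let $\bar A$ be the adjacency matrix of the complement, of degree $\bar d=n-1-d$. On $\one^\perp$, both $A$ and $\bar A$ have norm at most $\lambda:=2\sqrt d\log n$. For a function $F$ of the four vertices,
\begin{equation}\label{four}
\av{\chi F}=(nd)^{-2}\sum_{x,y,x',y'}A_{xy}\bar A_{yx'}A_{x'y'}\bar A_{y'x}F .
\end{equation}

Let $F$ be a product of two entries of $G$, $\dot G$ or their conjugates, and freeze $x',y'$. By the spectral decomposition, $\bar A_{yx'}\bar A_{y'x}F$ is the inner product of a vector depending on $x$ and a vector depending on $y$. The product of their maximal norms is at most $\Gamma^2$. Replacing $A_{xy}$ by $d/n$ thus changes the sum over $x,y$ by at most $\lambda n\Gamma^2$. Treat the other three factors in turn in the same way. We obtain
\[
\av{\chi F}=\varkappa^2\,\mathbf EF+O(\lambda\Gamma^2/d)=\varkappa^2\,\mathbf EF+o(1/p),
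\]
where $\mathbf E$ averages over four independent uniform vertices. Under $\mathbf E$, the vectors $\mathbf a$ and $\mathbf b$ are independent, with covariance $2/n$ times the identity on $\one^\perp$. Hence
\[
\mathbf EM_{11}M_{22}=4s^2,\qquad\mathbf E|\dot M_{12}|^2\le\mathbf E|M_{12}|^2=\frac{4\im s}K,\qquad
\mathbf E(\im\dot M_{12})^2=4\sum_{k\ge2}(\im\dot c_k)^2 .
\]
Since $Y=-2hM_{12}+O(h^2K_1^2)$ and $\dot Y=-2h\dot M_{12}+O(h^2K_1^2)$, the two assertions on second moments follow. We also get $\av{\chi\det M}=4\varkappa^2s^2+o(1)$.

The linear term needs more precision. By symmetry and \eqref{four},
\[
\av{\chi M_{12}}=2(nd)^{-2}\sum_{x,y}\bigl[A_{xy}(\bar AA\bar A)_{xy}-\bar A_{xy}(A\bar AA)_{xy}\bigr]G_{xy}.
\]
The two triple products differ from the constant matrices with entries $d\bar d^{\,2}/n$ and $d^2\bar d/n$ by at most $\sqrt n\,\lambda^3$ in Frobenius norm. Replacing them by these constants costs $O((nd)^{-2}n^{3/2}K_1\lambda^3)=o(h)$. As $\tr AG=nds_1$ and $\tr\bar AG=-nds_1-ns$, we get
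\[
\av{\chi M_{12}}=2\varkappa s_1+o(h)=2\varkappa^2h(1+zs)+o(h).
\]
Insert these averages into $Y=-2hM_{12}-h^2\det M+O(|Y|^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{drift} for large degrees]
By \eqref{det}, $|\Xi|\le\vartheta p|\dot Y|=o(1)$. Lemma \ref{dense} and Cauchy--Schwarz give $\av{\chi|Y||e^\Xi-1|}\le C\vartheta h^2$. The claim follows with $\mathcal Z=\varkappa^2$.
\end{proof}

\subsection{The Stieltjes transform and the eigenvalue counts}\label{stieltjes}

\begin{prop}\label{tail}
For $0<\delta\le\delta_0$ there is $c(\delta)>0$, independent of $T$, such that for each $z=E+ip/n$ with $|E|\le E_0$,
\[
\PP(\cG\text{ tame},\ |s(z)-m_d(z)|>\delta)\le e^{-c(\delta)p^2}.
\]
\end{prop}

\begin{proof}
Consider the vertical segment $p\le K\le K_1$ above $E$. On it, $m_d$ and the coefficients of $q$ differ by $o(1)$ from their values at $E$. In \eqref{quad} we have $\max(|B|,|B'|)\ge c$. Hence one of the two circles about $m_d(E)$ with radii $\delta/4$ and $\delta/2$ satisfies $|q(\mu)|\ge c\delta^2$ at all its points $\mu$, for all $z$ on the segment.

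Fix such $\mu$ and $z$. Choose $\sigma\in\cp$ with $|\sigma|=1$ and $\sigma\log(1-4h^2q(\mu))>0$. For small constants $r,\vartheta$ depending on $\delta$, put
\[
\theta=\vartheta p^2,\qquad\psi=\exp\bigl(\theta\,(r-|s-\mu|)_+\bigr).
\]
By \eqref{odd},
\begin{equation}\label{balance}
\EE\,\re\sigma\av{\chi Y(\psi\tilde\psi-1)}=0 .
\end{equation}
By \eqref{det}, the integrand vanishes unless $|s-\mu|\le2r$. For a good graph with $|s-\mu|\le2r$, apply Proposition \ref{drift} with $e^\Xi=\tilde\psi/\psi$ and with $\Xi=0$. If $r$ and $\vartheta$ are small enough, we get
\[
\re\sigma\av{\chi Y\psi\tilde\psi}\ge c\delta^2h^2e^{-p}\psi^2,\qquad|\av{\chi Y}|\le Ch^2e^p .
\]
Since $\psi\le n^{O(1)}$, the tame graphs that are not good contribute $O(n^{-\beta})$ to \eqref{balance}, for every $\beta$. Also $\psi^2\ge e^{\theta r}$ when $|s-\mu|\le r/2$. Therefore
\begin{equation}\label{ball}
\PP(\cG\text{ good},\ |s-\mu|\le r/2)\le e^{3p-r\vartheta p^2}.
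\end{equation}

For a good graph, $s=m_d(E)+o(1)$ at the top of the segment, by Proposition \ref{weak} or \eqref{input}. If $|s-m_d|>\delta$ at the bottom, then $s$ crosses the chosen circle. Since $|\dot s|\le\im s$, the event in \eqref{ball} then occurs at one of $O(\log n)$ geometrically spaced heights, and for one of $O(1)$ points $\mu$. A union bound completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\delta\le\delta_0$. For large degrees take $E_0=C_{\beta+1}+3$. Let $\eta=p/n$. Apply Proposition \ref{tail} with $\delta/4$ to a grid of energies with spacing $1/n$, and use $|\dot s|\le\im s$ between the grid points. It follows that the probability that $\cG$ is tame and
\[
\sup_{E\in\rr}|\im s(E+i\eta)-\pi f_d(E)|>\delta/2
\]
is at most $O(n^{1-cT^2})$, plus $O(n^{-\beta-1})$ for large degrees. Here $c$ depends on $\delta$ and $\beta$. We have used that $\im s\le4\eta$ for $|E|\ge E_0$, by the bounds on the extreme eigenvalues.

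For small degrees we must still remove the tameness. Take $k=\lceil\beta\rceil+1$ in Lemma \ref{tame}(ii). Fewer than $k$ switchings change $s$ by at most $k\pi/p=o(1)$. A given graph can be reached in this way from at most $n^{4k}$ graphs, and all graphs are equally likely. So, if $T$ is large, then for every degree we have, with probability at least $1-n^{-\beta}$,
\begin{equation}\label{smooth}
|\im s(E+i\eta)-\pi f_d(E)|\le\delta\qquad\text{for all }E\in\rr .
\end{equation}

On this event every interval of length $\eta$ contains at most $Cp$ eigenvalues. For $|I|\ge2\eta$, let $F(x)=\pi^{-1}\int_I\eta\,((x-E)^2+\eta^2)^{-1}dE$. By \eqref{smooth}, $\sum_{k\ge2}F(\lambda_k)$ is within $\delta n|I|/\pi$ of $n\int_If_d$. At distance $t$ from the nearer endpoint of $I$, we have $|F-\one_I|\le C\min(1,\eta/t,\eta|I|/t^2)$. Hence
\[
\Bigl|\cN_I-\sum_{k\ge2}F(\lambda_k)\Bigr|\le Cp\log(|I|/\eta).
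\]
The right side is less than $\delta n|I|/2$ once $|I|\ge C(\delta)\eta$.
\end{proof}

\subsection{Optimality of the scale}\label{lower}

\begin{proof}[Proof of Theorem \ref{sharp}]
Take $E_0=3$, $z=i\eta$ and $\eta=p/n$. We choose a small absolute constant $\vartheta$ and then a much smaller absolute constant $\delta$. Put $T=t/\delta$ and $\theta=\vartheta p^2$. Let $\cF$ be the set of good graphs for which $|s-m_d|\le\delta_0$ and \eqref{law} holds on all intervals of length $\delta\eta=t\sqrt{\log n}/n$.

Partition the line into such intervals. On $\cF$ we then have $p^{-1}\sum_{k\ge2}g(\lambda_k/\eta)=f_d(0)\int g+O(\delta)$ whenever $|g(x)|+|g'(x)|\le C/(1+x^2)$. Since $c_k=p^{-1}(\lambda_k/\eta-i)^{-1}$ and $\dot c_k=p^{-1}(\lambda_k/\eta-i)^{-2}$, this gives
\begin{equation}\label{onF}
|\im(s-m_d)|+|\dot s|\le C_0\delta,\qquad p\sum_{k\ge2}(\im\sigma\dot c_k)^2\ge c\quad\text{for all }|\sigma|=1 .
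\end{equation}
Let $\Xi=\theta\im(\tilde s-s)=-\vartheta p\,\im(\dot D/D)$. We claim that
\begin{equation}\label{grow}
\av{\chi(e^\Xi-1)}\ge h^2\qquad\text{on }\cF .
\end{equation}

For large degrees, apply Cauchy's estimate to the formula for $\av{\chi Y}$ in Lemma \ref{dense}, on the disc of radius $\eta/2$ about $z$. For a good graph with $s=O(1)$, it gives
\begin{equation}\label{Ydot}
\av{\chi\dot Y}=O(h^2|\dot s|)+o(h^2).
\end{equation}
So $\av{\chi\Xi}\ge-C\delta\vartheta h^2p$ on $\cF$. The same lemma and \eqref{onF} give $\av{\chi\Xi^2}\ge c\vartheta^2h^2p$. As $\Xi=o(1)$, \eqref{grow} follows.

For small degrees, use the notation of Section \ref{small}. We have $\dot D=D'(M)[\dot M]$, where
\[
D'(M)[W]=-2h(1-hM_{12})W_{12}-h^2(M_{22}W_{11}+M_{11}W_{22}).
\]
By \eqref{meanM} and \eqref{onF}, $D'(M)[\av{\dot M}]=O(h^2\delta)$ on $\cM$. Also $D'(M)/D(M)$ differs from $D'(\bar M)/D(\bar M)$ by $O(h^2S/\sqrt p)$ there. By \eqref{near}, on $\cM$,
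\[
\Xi=X+O\bigl(\vartheta h^2(\delta p+S^2)\bigr),\qquad
X=-\vartheta p\,\im\sum_{k\in J}\dot c_k\frac{D'(\bar M)[W_k]}{D(\bar M)} .
\]
Let $X^g$ be $X$ with the $\xi_k$ replaced by their Gaussian counterparts. Then $X^g=\sum\nu_i(g_i^2-1)$, with independent standard Gaussians $g_i$, and
\[
|\nu_i|\le C\vartheta h,\qquad c\vartheta^2h^2p\le\sum\nu_i^2\le C\vartheta^2h^2p .
\]
The lower bound comes from the off-diagonal entries of the $W_k$. It uses \eqref{onF}, where the indices outside $J$ contribute $o(1)$, and $1-h\bar M_{12}=1-2/d+o(1)$. Hence $\EE e^{X^g/2}\ge e^{c\vartheta^2h^2p}$ and $\EE e^{|X^g|}\le2e^{C\vartheta^2p}$.

Let $\mathcal P$ be the Taylor polynomial of $e^x$ of odd degree $l\in[p,p+2]$. For real $x$ we have $\mathcal P(x)\le e^x$, $|\mathcal P(x)|\le e^{|x|}$ and $e^x-\mathcal P(x)\le2^{-l}e^{2|x|}$. Comparing moments with $X^g$ and using \eqref{subg}, we get, for small $\vartheta$,
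\[
\av{\one_\cM e^{X/2}}\ge\av{\mathcal P(X/2)}-\av{\one_{\cM^c}}^{1/2}\av{\mathcal P(X/2)^2}^{1/2}\ge e^{c\vartheta^2h^2p}-e^{-cp}.
\]
By \eqref{subg} and Jensen's inequality, $\av{\one_\cM e^{X-\Xi}}\le e^{C\vartheta h^2(\delta p+1)}$. Cauchy--Schwarz now gives $\av{\one_\cM e^\Xi}\ge e^{c\vartheta^2h^2p}$, if $\delta$ is small compared with $\vartheta$. This proves \eqref{grow}.

Let $\varphi:\cp\to[0,1]$ be a fixed smooth function. We take it equal to one near the set $\{|\varrho|\le\delta_0,\ |\im\varrho|\le C_0\delta\}$, and supported in the dilate of this set by $3/2$. Put $\Psi(s)=e^{\theta\im(s-m_d)}\varphi(s-m_d)$. By \eqref{odd},
\[
\EE\av{\chi(\Psi(\tilde s)-\Psi(s))}=0 .
\]
On $\cF$ the integrand is at least $h^2e^{-C_0\delta\theta}$, by \eqref{grow}. On any other good graph it is at least $-h^2e^{2C_0\delta\theta}$. For small degrees this is because $\Psi\le e^{3C_0\delta\theta/2}$ and $h^{-2}=n^{o(1)}$. For large degrees it follows from Taylor's formula, since $\av{\chi(\tilde s-s)}$ and $\av{\chi|\tilde s-s|^2}$ are $O(h^2)$ near the support of $\Psi$, by \eqref{Ydot} and Lemma \ref{dense}. The remaining graphs contribute $O(n^{-\beta})$ for every $\beta$. Since $\cG$ is good with probability $1-o(1)$, we conclude that
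\[
\PP(\cG\text{ good},\ \cG\notin\cF)\ge\tfrac13e^{-3C_0\delta\vartheta p^2}.
\]
By Proposition \ref{tail}, the good graphs with $|s-m_d|>\delta_0$ have probability at most $e^{-c(\delta_0)p^2}$. This is much smaller if $\delta$ is small. So \eqref{law} fails on an interval of length $\delta\eta$ with probability at least $e^{-Cp^2}=n^{-Ct^2/\delta^2}$.
\end{proof}

\section{Gaussian behavior of eigenvectors}\label{gauss}

We return to the setting of Section \ref{coarse}, and fix $\eta=n^{-1/1000}$.

\begin{prop}\label{wave}
Nearly all tame graphs have the following property. Let $|E|\le2$, and let $u:\{1,\ldots,n\}\to\rr^2$ satisfy
\[
\sum_xu(x)=0,\qquad\|u\|_\infty\le\frac1{d\log n},\qquad\|(H-E)u\|_\infty\le\eta .
\]
Then $U^e=(u(x),u(y))\in\rr^4$ satisfies
\[
\bigl|\av{e^{t\cdot U^e}}-\exp\bigl(\tfrac12\av{(t\cdot U^e)^2}\bigr)\bigr|\le\eta^{1/5}\qquad\text{for all }t\in\cp^4,\ |t|\le1 .
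\]
\end{prop}

\begin{proof}
Suppose that the tame graphs that satisfy Proposition \ref{weak} and have a counterexample $(E,u)$ have probability at least $\exp(-n^{0.02})$. We derive a contradiction.

Choose one counterexample for each such graph. Round $E$ to a multiple of $1/n$, so that now $\|(H-E)u\|_\infty\le2\eta$. Put $\kappa=\eta^3$. Classify the graphs by $E$ and by the numbers of directed edges for which $(u(x),u(y))$ lies in each cell of the grid $\kappa\mathbb Z^4$. There are at most $\exp(n^{0.02})$ classes, so some class has probability at least $\exp(-2n^{0.02})$.

From now on, $\cG$ is uniform in this class, the neighbors of each vertex are ordered uniformly at random, and $o$ is a uniform vertex. Let $U=(U_0,\ldots,U_d)$ list the values of $u$ at $o$ and its neighbors, and let $U^e=(U_0,U_1)$. The pairs $(U_0,U_i)$ have a common symmetric law, and $\EE U=0$. This law can be coupled within $C\kappa$ to the edge law of each graph of the class. So it suffices to prove the stated estimate for it, with error $d^C\eta^{1/4}$.

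Put $z=E+i\eta$ and $\tau=\eta/\im m_d$. Since $|E|\le2$, we have $\eta/2\le\tau\le C\sqrt\eta$. Let $Z=(Z_0,\ldots,Z_d)$ and $Z^e=(Z_0,Z_1)$ be the Gaussian vectors of Lemma \ref{tree}, independent of $U$. We use the norms $|\cdot|_*$, $|\cdot|_e$ and the form $Q$ of that lemma. Note that $|U|_*\le1$ and $|U^e|_e\le1$.

\medskip\noindent\emph{Step 1: an entropy inequality.}
Write $\Ent$ for the Shannon entropy of a discrete variable and for the differential entropy of a continuous one. We show that
\begin{equation}\label{entropy}
\Ent(Z)-\tfrac d2\Ent(Z^e)\le\Ent(U+Z)-\tfrac d2\Ent(U^e+Z^e)+\eta^2 .
\end{equation}
Given $\cG$, let $g$ be a centered Gaussian field on the vertices, with two independent components of covariance $\im G/\im m_d=\tau|H-z|^{-2}$. Let $v$ be $u+g$ rounded to $\kappa\mathbb Z^2$. Let $v_*$ list the values of $v$ at $o$ and its neighbors, and let $\hat\mu$ be the empirical law of $(v(x),v(y))$ over directed edges.

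The graph with its orderings is a pairing $\Pi$ of $nd$ half-edges. A uniform pairing is simple with probability $e^{-O(d^2)}$ \cite{McK85}. Hence $\Ent(\Pi)\ge\frac{nd}2\log\frac{nd}e-n^{0.1}$. The collection of all $n$ lists of values of $v$ around the vertices has entropy at most $n\Ent(v_*)$, by subadditivity and concavity. Given this collection, a half-edge of type $(\alpha,\alpha')$ must be paired with one of type $(\alpha',\alpha)$. So there are at most $\prod_{\alpha,\alpha'}\sqrt{(nd\,\hat\mu(\alpha,\alpha'))!}$ possible pairings. The expected number of types that occur is at most $\pl\,\eta^{-13}$, since $g$ has variances $O(\eta^{-1/2})$. Stirling's formula and the chain rule for $\Ent(\Pi,v)$ now give
\begin{equation}\label{count}
n^{-1}\Ent(v\mid\Pi)\le\Ent(v_*)-\tfrac d2\EE\Ent(\hat\mu)+n^{-1/2}.
\end{equation}
We estimate the three entropies in turn. We use that spreading a law uniformly over each cell of a grid increases its differential entropy.

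First,
\[
n^{-1}\Ent(v\mid\Pi)+2\log\kappa\ge\log(2\pi e\tau)-\tfrac2n\EE\log|\det(H-z)| .
\]
By Proposition \ref{weak}, $\varrho(z')=n^{-1}\tr G(z')-m_d(z')$ is $O(n^{-1/11})$ on $\mathbf D\cap\{\im z'\ge n^{-1/11}\}$. The same bound follows on the whole boundary of the square $[-d,d]+i[-d,d]$, which stays away from the spectrum. The maximum principle for $z'^2\varrho(z')$ gives $|\varrho(z')|\le Cd^2n^{-1/11}|z'|^{-2}$ outside the square. Integrating from $z$ to $E+i\infty$, we get
\[
n^{-1}\log|\det(H-z)|=\int\log|x-z|f_d(x)\,dx+O(dn^{-1/11}).
\]
By Lemma \ref{tree}(ii), therefore,
\begin{equation}\label{e1}
n^{-1}\Ent(v\mid\Pi)+2\log\kappa\ge\Ent(Z)-\tfrac d2\Ent(Z^e)-\eta^3 .
\end{equation}

Next, the bound on $V$ shows that the covariance of $g$ on a random star differs from that of $Z$ by at most $\eta^{90}$ on average, in trace norm. The same holds for two independent random edges, compared with two independent copies of $Z^e$. We use the inequality $\|\Sigma^{1/2}-\Sigma'^{1/2}\|_{\rm Frob}^2\le\|\Sigma-\Sigma'\|_{\rm tr}$ to couple $g$ with $Z$, given $\Pi$ and $o$. Let $X'$ be $v_*$ spread uniformly over its cell. Since $|\cdot|_*^2\le C\eta^{-1}|\cdot|^2$, we get $\EE|X'-U-Z|_*^2\le Cd\eta^5$. Let $f$ be the density of $U+Z$. In the norm $|\cdot|_*$, the gradient of $\log f$ at $X$ is at most $1+|X|_*$. Hence
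\begin{equation}\label{e2}
\Ent(v_*)+2(d+1)\log\kappa=\Ent(X')\le-\EE\log f(X')\le\Ent(U+Z)+Cd\eta^{5/2}.
\end{equation}

Finally, let $\mu$ be the law of the rounding of $U^e+Z^e$. The covariance of $Z^e$ is uniformly nondegenerate, so perturbing its mean or covariance causes at most a proportional change in total variation. Thus, for each graph of the class, $\EE[\hat\mu\mid\cG]$ is within $C\kappa$ of $\mu$. By the comparison for two edges, the mass that $\hat\mu$ gives to any set has conditional variance at most $C\eta^{90}$. Merge the cells outside $[-\log n,\log n]^4$ into one symbol. This can only decrease $\Ent(\hat\mu)$, and it changes $\Ent(\mu)$ by less than $\kappa$. There remain $\pl\,\eta^{-12}$ symbols, so the merged laws have expected total variation distance at most $C\kappa$. Laws at distance $\Delta$ on at most $n$ symbols have entropies within $\Delta\log(en/\Delta)$ of each other. Hence
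\begin{equation}\label{e3}
\EE\Ent(\hat\mu)+4\log\kappa\ge\Ent(U^e+Z^e)-C\kappa\log n .
\end{equation}
Insert \eqref{e1}--\eqref{e3} into \eqref{count}. The terms in $\log\kappa$ cancel, and \eqref{entropy} follows.

\medskip\noindent\emph{Step 2: conditional means.}
For $0\le r\le1$, let $X=\sqrt r\,U+Z$ and $\hat U=\EE[U\mid X]$. By symmetry there is a function $\psi$, depending on $r$, such that
\[
\hat U^i:=\EE[(U_0,U_i)\mid X_0,X_i]=(\psi(X_0,X_i),\psi(X_i,X_0)).
\]
The identity of Guo, Shamai and Verd\'u \cite{GSV} for a Gaussian channel states that
\[
\Ent(U+Z)-\Ent(Z)=\frac12\int_0^1\bigl(\EE|U|_*^2-\EE|\hat U|_*^2\bigr)dr,
\]
and likewise for the edge. By \eqref{entropy} and Lemma \ref{tree}(i),
\[
\int_0^1\Bigl(\EE|\hat U|_*^2-\frac d2\EE|\hat U^1|_e^2\Bigr)dr\le\frac{\EE|((H-z)u)(o)|^2}\tau+2\eta^2\le\frac{C\eta^2}\tau .
\]
By the same lemma and symmetry, the integrand is at least
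\[
\sum_{i=1}^d\EE\bigl[Q(\hat U_0,\hat U_i)-Q(\hat U^i)\bigr]=\sum_{i=1}^d\EE\,Q\bigl((\hat U_0,\hat U_i)-\hat U^i\bigr).
\]
The equality holds because $\hat U^i$ is a conditional expectation of $(\hat U_0,\hat U_i)$. The least eigenvalue of $Q$ is at least $c(\im\zeta)^2\ge ch^2\eta^2/\tau^2$. So we can fix $r\in[1/2,1]$ with $\EE|(\hat U_0,\hat U_i)-\hat U^i|^2\le C\tau$ for every $i$.

Since $\EE U=0$ and $|U|_*\le1$, Jensen's inequality shows that the density of $X$ with respect to the law of $Z$ is at least $e^{-1/2}$. Also $|h\sum_i\hat U_i-E\hat U_0|\le2\eta$. Writing $\|\cdot\|$ for the $L^2$ norm under the law of $Z$, we obtain
\begin{equation}\label{func}
\|\psi(Z_0,Z_1)-\psi(Z_0,Z_2)\|\le C\sqrt\tau,\qquad
\Bigl\|h\sum_{i=1}^d\psi(Z_i,Z_0)-E\psi(Z_0,Z_1)\Bigr\|\le Cd\sqrt\tau .
\end{equation}

\medskip\noindent\emph{Step 3: $\psi$ is nearly affine.}
Write $Z_i=\rho Z_0+\sqrt{1-\rho^2}\,Z_i'$, as in Lemma \ref{tree}(iii). Expand a function $F(Z_0,Z_i')$ in Hermite polynomials of $Z_i'$, and let $F_i^{(l)}$ be the part of degree $l$. Different degrees are orthogonal, also across different $i$. For $i\ne i'$, the inner product of $F_i^{(l)}$ and $F_{i'}^{(l)}$ is $(-|\zeta|^2)^l\|F_1^{(l)}\|^2$. As $|\zeta|^2\le1/(d-1)\le1/2$, this gives
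\[
\|F_1^{(l)}-F_2^{(l)}\|^2\ge\|F_1^{(l)}\|^2\quad(l\ge1),\qquad
\Bigl\|\sum_iF_i^{(l)}\Bigr\|^2\ge\frac d2\|F_1^{(l)}\|^2\quad(l\ge2).
\]
By the first inequality and \eqref{func}, $\psi(Z_0,Z_1)$ is within $C\sqrt\tau$ of $\psi_0(Z_0):=\EE[\psi(Z_0,Z_1)\mid Z_0]$. Therefore $\|h\sum_i\psi_0(Z_i)-E\psi_0(Z_0)\|\le Cd\sqrt\tau$. By the second inequality, the part of $\psi_0(Z_1)$ of degree at least two in $Z_1'$ has norm at most $Cd\sqrt\tau$.

For a Hermite polynomial of degree $k\ge2$ in $Z_1$, that part carries a fraction
\[
\PP\bigl(\mathrm{Bin}(k,1-\rho^2)\ge2\bigr)\ge(1-\rho^2)^2\ge1/81
\]
of the squared norm, and different $k$ remain orthogonal. Hence $\psi_0$ is within $Cd\sqrt\tau$ of its affine part. With $X^e=(X_0,X_1)$, we conclude that
\[
\EE[U^e\mid X^e]=\mathbf c+\mathbf CX^e+\mathcal R(X^e),\qquad\|\mathcal R(Z^e)\|\le\delta_1:=Cd\eta^{1/4}.
\]
Here $\|\mathbf C\|=o(1)$, because $|\psi|\le1/\log n$.

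Let $\Phi(t)=\EE e^{t\cdot U^e}$, and let $\Sigma$ be the covariance of $Z^e$. Multiply the last identity by $e^{t\cdot X^e/\sqrt r}$ and take expectations. The density of $X^e$ with respect to the law of $Z^e$ is at most $e^{|\cdot|_e}$. So, for $|t|\le1$,
\[
(I-\sqrt r\,\mathbf C)\nabla\Phi(t)=(\mathbf c+r^{-1/2}\mathbf C\Sigma t)\Phi(t)+O(\delta_1).
\]
Setting $t=0$ gives $\mathbf c=O(\delta_1)$. Thus $\nabla\Phi(t)=\mathbf Bt\,\Phi(t)+O(\delta_1)$ for a bounded matrix $\mathbf B$. Integration along rays gives $\Phi(t)=e^{t^T\mathbf Bt/2}+O(\delta_1)$. Cauchy's estimate at zero then gives $t^T\mathbf Bt=\EE(t\cdot U^e)^2+O(\delta_1)$. This is the required estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vectors}\textup{(ii)}]
By part (i) and its proof, $|J|\le\pl$ and $\sqrt n\|u_k\|_\infty\le\pl$. The eigenvalues indexed by $J$ lie within $2n^{-1/100}$ of some $E\in[-2,2]$. Consider a real linear form in the variables $\sqrt n\,u_k(x)$, $\sqrt n\,u_k(y)$, $k\in J$, with coefficients at most $\log n$. After division by a power of $\log n$, it equals $t\cdot U^e$ for some $u$ and $t$ as in Proposition \ref{wave}. By Cauchy's estimate, its $l$th moment differs from the Gaussian one by at most $l!\,\pl^{\,l}\eta^{1/5}$. Now use the polarization identity
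\[
X_1\cdots X_l=\frac1{2^l\,l!}\sum_{\sigma\in\{\pm1\}^l}\sigma_1\cdots\sigma_l\Bigl(\sum_i\sigma_iX_i\Bigr)^l .
\]
It bounds the error in a mixed moment by $\pl^{\,l}\eta^{1/5}$. This is at most $n^{-1/6000}$ for $l\le(\log n)^{3/4}$.
\end{proof}

\section*{Appendix: A Gaussian field on the regular tree}

Let $z=E+i\eta$ and $\tau=\eta/\im m_d$. Consider the centered $\rr^2$-valued Gaussian field on the infinite $d$-regular tree whose two components are independent, each with covariance $\im(m_d\zeta^{\dist})/\im m_d$. Let $Z=(Z_0,\ldots,Z_d)$ be its values at a vertex and its neighbors, and let $Z^e=(Z_0,Z_1)$. Put
\[
Q(X_0,X_1)=\frac{\im m_d}{\im m}\,|X_1-\zeta X_0|^2,\qquad\text{where}\quad
\frac{\im m_d}{\im m}=\frac{1+|\zeta|^2}{|1-\zeta^2|^2}\in[c,C].
\]

\begin{lemma}\label{tree}
\textup{(i)} The densities of $Z$ and $Z^e$ are proportional to $e^{-|X|_*^2/2}$ and $e^{-|X|_e^2/2}$, where
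\[
|X|_*^2=\frac1\tau\Bigl|h\sum_{i=1}^dX_i-zX_0\Bigr|^2+\sum_{i=1}^dQ(X_0,X_i),\qquad
|X|_e^2=Q(X_0,X_1)+Q(X_1,X_0).
\]

\textup{(ii)} $\Ent(Z)-\frac d2\Ent(Z^e)=\log(2\pi e\tau)-2\int\log|x-z|\,f_d(x)\,dx$.

\textup{(iii)} We have $Z_i=\rho Z_0+\sqrt{1-\rho^2}\,Z_i'$ with $\rho^2\le8/9$. The $Z_i'$ are standard Gaussian vectors, independent of $Z_0$, with pairwise correlation $-|\zeta|^2$ in each component.
\end{lemma}

\begin{proof}
(i) Let $P$ be the tree resolvent restricted to the star or to the edge. By the Schur complement formula, $P^{-1}$ has the entry $h$ on each edge, and its other off-diagonal entries vanish. Its diagonal entries are $-z$ at the center of the star, and $-z-m=1/m$ at every other vertex. So $\mathsf D=-\im P^{-1}$ is diagonal, with corresponding entries $\eta$ and $\im m/|m|^2$. Since $\im P=P\mathsf D\bar P$, every real vector $X$ satisfies
\[
X^T(\im P)^{-1}X=\sum_i|(P^{-1}X)_i|^2/\mathsf D_{ii}.
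\]
This gives both formulas.

(ii) The determinant of $P$ is $m^dm_d$ for the star and $mm_d$ for the edge. So $\det\im P$ equals $\eta|m_d|^2(\im m)^d$ and $|m_d/m|^2(\im m)^2$, respectively. Hence the left side of (ii) is
\[
\log(2\pi e\tau)+2\log|m|+(d-2)\log|1-\zeta^2| .
\]
It remains to note that $\int\log(z-x)f_d(x)\,dx=-\log(-m)-\frac{d-2}2\log(1-\zeta^2)$. Indeed, both sides have derivative $-m_d$ and equal $\log z+o(1)$ at infinity.

(iii) Let $\rho$ and $\rho'$ be the correlations at distances one and two. Substituting $m_d=-\zeta/(h(1-\zeta^2))$ gives
\[
\rho=\frac{2\re\zeta}{1+|\zeta|^2},\qquad1-\rho^2=\frac{|1-\zeta^2|^2}{(1+|\zeta|^2)^2},\qquad1-\rho'=\frac{|1-\zeta^2|^2}{1+|\zeta|^2}.
\]
Thus $\rho^2\le8/9$, since $|\zeta|^2\le1/2$, and $(\rho'-\rho^2)/(1-\rho^2)=-|\zeta|^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} Backhausz, \'A. and Szegedy, B. (2019). On the almost eigenvectors of random regular graphs. \emph{Ann. Probab.} \textbf{47}.

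\bibitem{BHY} Bauerschmidt, R., Huang, J. and Yau, H.-T. (2019). Local Kesten--McKay law for random regular graphs. \emph{Comm. Math. Phys.} \textbf{369}.

\bibitem{BKY} Bauerschmidt, R., Knowles, A. and Yau, H.-T. (2017). Local semicircle law for random regular graphs. \emph{Comm. Pure Appl. Math.} \textbf{70}.

\bibitem{BB} Ben Arous, G. and Bourgade, P. (2013). Extreme gaps between eigenvalues of random matrices. \emph{Ann. Probab.} \textbf{41}.

\bibitem{Bor} Bordenave, C. (2020). A new proof of Friedman's second eigenvalue theorem and its extension to random lifts. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{53}.

\bibitem{BH} Bourgade, P. and Huang, J. (2026). Loop equations characterize random matrix statistics. Preprint, arXiv:2607.07617.

\bibitem{BMP} Bourgade, P., Mody, K. and Pain, M. (2022). Optimal local law and central limit theorem for $\beta$-ensembles. \emph{Comm. Math. Phys.} \textbf{390}.

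\bibitem{Cha} Chatterjee, S. (2007). Stein's method for concentration inequalities. \emph{Probab. Theory Related Fields} \textbf{138}.

\bibitem{CGJ} Cook, N., Goldstein, L. and Johnson, T. (2018). Size biased couplings and the spectral gap for random regular graphs. \emph{Ann. Probab.} \textbf{46}.

\bibitem{DP} Dumitriu, I. and Pal, S. (2012). Sparse regular random graphs: Spectral density and eigenvectors. \emph{Ann. Probab.} \textbf{40} 2197--2235.

\bibitem{Gei} Geisinger, L. (2015). Convergence of the density of states and delocalization of eigenvectors on random regular graphs. \emph{J. Spectr. Theory} \textbf{5}.

\bibitem{GSV} Guo, D., Shamai, S. and Verd\'u, S. (2005). Mutual information and minimum mean-square error in Gaussian channels. \emph{IEEE Trans. Inform. Theory} \textbf{51}.

\bibitem{He} He, Y. (2024). Spectral gap and edge universality of dense random regular graphs. \emph{Comm. Math. Phys.} \textbf{405}. arXiv:2203.07317.

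\bibitem{HHW} He, Y., Huang, J. and Wang, X. (2026). Bulk universality of random regular graphs. Preprint, arXiv:2610.08127.

\bibitem{HMY} Huang, J., McKenzie, T. and Yau, H.-T. (2024). Ramanujan property and edge universality of random regular graphs. Preprint, arXiv:2412.20263.

\bibitem{HY} Huang, J. and Yau, H.-T. (2024). Spectrum of random $d$-regular graphs up to the edge. \emph{Comm. Pure Appl. Math.} \textbf{77}.

\bibitem{McK81} McKay, B. D. (1981). The expected eigenvalue distribution of a large regular graph. \emph{Linear Algebra Appl.} \textbf{40} 203--216.

\bibitem{McK85} McKay, B. D. (1985). Asymptotics for symmetric 0--1 matrices with prescribed row sums. \emph{Ars Combin.} \textbf{19A}.

\bibitem{OAI} OpenAI (2026). GOE bulk universality for fixed-degree random regular graphs. Preprint, github.com/openai/math.

\bibitem{TY} Tikhomirov, K. and Youssef, P. (2019). The spectral gap of dense random regular graphs. \emph{Ann. Probab.} \textbf{47}.

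\bibitem{TVW} Tran, L., Vu, V. and Wang, K. (2013). Sparse random graphs: Eigenvalues and eigenvectors. \emph{Random Structures Algorithms} \textbf{42}.

\end{thebibliography}
\end{document}
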